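# Uniform a priori bounds and MLC for all primitive renormalizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blokh, Levin, Oversteegen and Timorin showed that satellite renormalizations of large relative period have small modulus. We prove that primitive renormalizations of quadratic polynomials never degenerate: their moduli have an absolute lower bound, independent of the period and the combinatorics. We also prove that the diameter of every primitive copy of the Mandelbrot set is comparable to the inner radius of its main component. Consequently the Mandelbrot set is locally connected at every parameter with infinitely many primitive renormalizations, and at every real parameter.

## 1. Introduction

Let $f=f_c(z)=z^2+c$, and let $\mathcal M$ be the Mandelbrot set. A *renormalization* of period $n\ge2$ is a quadratic-like restriction $f^n:U\to V$ with $0\in U$ and connected filled Julia set $K_0$. We consider only simple renormalizations. A renormalization is *primitive* if the sets $K_j=f^j(K_0)$, $0\le j<n$, are pairwise disjoint, and *satellite* otherwise. Lower bounds on $\operatorname{mod}(V\setminus\overline U)$ are called *a priori bounds*. They are the main tool for the conjecture that $\mathcal M$ is locally connected (MLC).

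By [BLOT], a satellite renormalization of relative period $s$ satisfies $\operatorname{mod}(U\setminus K_0)<2\pi/\ln(4(s+1))$. That paper was motivated by the question of how general the absence of bounds is. We show that, for quadratic polynomials, it occurs only at satellite levels.

### Previous results

Yoccoz proved MLC at all parameters that are not infinitely renormalizable [H]. For real infinitely renormalizable maps, a priori bounds are classical [Su, LS, GS, LY], but they were not known to imply MLC. Bounds and MLC were known in the following cases:

- high type under the secondary limbs condition (Lyubich [Ly]);
- bounded primitive type (Kahn [K]);
- primitive types bounded away from the main molecule (Kahn–Lyubich [KL1, KL2]);
- all bounded types (Dudko–Lyubich [DL]);
- parabolically bounded primitive types (Kahn–Kapiamba–Lyubich [KKL], extending [KL3]).

MLC is also known for some unbounded satellite types [Le, CS]. The general near-parabolic, near-neutral and virtually satellite primitive cases are listed as open in [KKL, §1]; see also [D].

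### New results

**Theorem A.** *There is an absolute constant $\mu>0$ such that every primitive renormalization of every quadratic polynomial can be realized by a quadratic-like map $f^n:U\to V$ with*
$$\operatorname{mod}(V\setminus \overline U)\ge\mu,\qquad V\cap K_j=\emptyset\quad(0<j<n).$$

**Theorem B.** *There is an absolute constant $C$ with the following property. If $\mathcal M'$ is a primitive copy of $\mathcal M$, with main hyperbolic component $H$ and center $c_H$, then*
$$\operatorname{diam}\mathcal M'\le C\operatorname{dist}(c_H,\partial H).$$
*In particular, $\sum(\operatorname{diam}\mathcal M')^2<\infty$, where the sum is over all primitive copies.*

For primitive components, this proves the comparability of diameters conjectured in [D, §1].

**Corollary C.** *If $f_c$ has infinitely many primitive renormalizations, then $\mathcal M$ is locally connected at $c$. Moreover, the Julia set of $f_c$ is locally connected and carries no invariant line field. The set of such parameters has zero area.*

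**Corollary D.** *The Mandelbrot set is locally connected at every point of $[-2,1/4]$.*

**Corollary E.** *Let $f_c$ be infinitely renormalizable. Suppose that the optimal moduli of its renormalizations tend to $0$, or that MLC fails at $c$. Then all but finitely many of its renormalizations are satellite, and their relative periods are unbounded.*

Conversely, by [BLOT], the moduli do tend to $0$ for satellite levels whose relative periods tend to infinity. We do not prove MLC in the case left by Corollary E.

The last corollary completes the proof of a conjecture of Levin and Przytycki, and answers a question of Shen for quadratic polynomials (see [LP]).

**Corollary F.** *Let $f_c$ be infinitely renormalizable, and let $J_\infty$ be the intersection of its cycles of small Julia sets. Every invariant probability measure on $J_\infty$ has zero Lyapunov exponent, and $\frac1k\log|(f_c^k)'(c)|\to0$.*

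### Idea of the proof

If the bound fails, two small Julia sets face each other across a long conformal strip. Within a bounded number of periods, each bank of the strip wraps completely around its Julia set. We draw a straight ray from these two sets to infinity. One of its preimages starts in the middle of the strip, and so must run along a third of its length.

The iterate involved has only a bounded number of critical values per small Julia set. For a typical strip it therefore has bounded distortion across most of the strip. This forces the straight ray to follow the Julia set for a long way, which a random ray does not do. No induction over renormalization levels is needed.

The estimate also improves the modulus of maps that are renormalizable only for a bounded time. This lets us continue quadratic-like restrictions over lemniscates in the parameter plane, and Theorem B follows.

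Lemma 3.1 is a form of the thin–thick decomposition of [K, KL3]. Step 2 of §4 adapts Kahn's idea that a wide arc which never breaks must be periodic. Lemma 2.2 is an elementary relative of a lemma of Benjamini and Schramm [BS], and of the packing argument in [BLOT].

### Standard facts

We use classical function theory, the collar theorem, and the following facts.

**(F1)** The set $K_0$ is determined by $f$ and $n$ [McM, Theorem 7.1]. The parameters with a primitive renormalization of period $n$ form finitely many disjoint compact sets, the *primitive copies*. Each is the connectedness locus of a holomorphic family of quadratic-like restrictions of $f_c^n$, and straightening maps it homeomorphically onto $\mathcal M$ [DH2, Ly].

**(F2)** Postcritically finite polynomials $f_c$ and $f_{c'}$ with periodic critical points are Thurston equivalent only if $c=c'$ [DH3].

**(F3)** Put $Q_a(c)=f_c^a(0)$. For $a\ge1$ the roots of $Q_a$ are simple. A root of $Q_a-Q_{a'}$, $a\neq a'$, at which $0$ is strictly preperiodic is simple [DH1, DH2].

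**(F4)** If the copies of $\mathcal M$ containing an infinitely renormalizable parameter $c$ shrink to $\{c\}$, then $\mathcal M$ is locally connected at $c$ [Ly, Sch].

Constants denoted by $C$, or implied by $\asymp$, are absolute unless a dependence is indicated. We write $D(w,r)$ for a Euclidean disk.

## 2. Three lemmas from function theory

**Lemma 2.1.** *Let $E$ be compact and $E'$ closed. Suppose that every curve in a family of modulus at least $a>0$ has closure meeting both sets. Then $\operatorname{dist}(E,E')\le e^{2\pi/a}\operatorname{diam}E$.*

*Proof.* If $\operatorname{dist}(E,E')>\operatorname{diam}E$, every curve crosses the round annulus with these two radii centered at a point of $E$. ∎

Let $P$ be a finite set and $\Lambda\ge1$. Call a disk $D(w,r)$ *$\Lambda$-crowded* if
$$\operatorname{diam}\big(P\cap D(w,\Lambda r)\big)>r/\Lambda .$$

**Lemma 2.2.** *A family of pairwise disjoint disks contains at most $C(\Lambda)\,\#P$ disks that are $\Lambda$-crowded.*

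*Proof.* Put $P_k=P$ for all very negative $k$. Inductively, let $P_{k+1}$ be a maximal $2^{k+1}$-separated subset of $P_k$. Every point of $P$ is within $2^{k+1}$ of $P_k$. Fix an integer $a$ with $2^a\ge16\Lambda$.

Let $D(w,r)$ be crowded, with $2^k\le r<2^{k+1}$. Then $D(w,2\Lambda r)$ contains two distinct points of $P_{k-a}$, and at most one of them lies in $P_{k+a}$. Charge the disk to one that does not. A point belongs to $P_{k-a}\setminus P_{k+a}$ for at most $2a$ values of $k$. For each $k$ it is charged at most $C(\Lambda)$ times, by comparison of areas. ∎

**Lemma 2.3.** *For every $A$ there is $\Lambda$ with the following property. Let $G$ be a polynomial with set of critical values $P$. Suppose that $D(w,r)$ is disjoint from $P$ and is not $\Lambda$-crowded. Then every inverse branch $g$ of $G$ on $D(w,r)$ satisfies*
$$G\big(D(g(w),\,A r|g'(w)|)\big)\subset D(w,\Lambda r).$$

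*Proof.* Normalize so that $w=g(w)=0$ and $r=g'(w)=1$. Suppose that $(G_k,g_k)$ are counterexamples with $\Lambda_k\to\infty$. After passing to a subsequence, there is $p\ne0$ such that the critical values of $G_k$ eventually leave every compact subset of $\mathbb C\setminus\{p\}$.

The germs $u_k(\zeta)=g_k(p-pe^\zeta)$ therefore continue to vertical strips that exhaust $\mathbb C$, and
$$G_k(u_k(\zeta))=p-pe^\zeta,\qquad u_k(0)=0,\qquad u_k'(0)=-p .$$
By the first identity, $u_k$ is injective on each disk of radius $\pi$ in its domain. By Koebe's theorem, a subsequence converges to a nonconstant entire function $u$.

The same identity shows that the $G_k$ are locally uniformly bounded on $u(\mathbb C)$, which omits at most one point. By the maximum principle they are uniformly bounded on $D(0,A)$. This contradicts $\Lambda_k\to\infty$. ∎

## 3. Shadows and chains

### Shadows

Let $Z_j$, $j\in\mathbb Z/n$, $n\ge2$, be pairwise disjoint full continua, none of them a point. Give $Y=\mathbb C\setminus\bigcup Z_j$ its hyperbolic metric. Let $L_j$ be the length of the simple closed geodesic surrounding $Z_j$ alone. The annulus between this geodesic and $Z_j$ is the *funnel* of $Z_j$. The funnels are disjoint. Their complement in $Y$, the convex core, has area $2\pi(n-1)$.

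Let $\Pi:\widetilde Y\to Y$ be the universal covering by a disk. A *side* is a component $J$ of the complement of the limit set in $\partial\widetilde Y$. It bounds a hyperbolic half-plane $W(J)$ that covers the funnel of some $Z_j$, and we say that $J$ lies *over* $Z_j$. Distinct sides have disjoint half-planes.

The *strip coordinate* of $J$, unique up to real translation, identifies $\widetilde Y$ with
$$S=\{0<\operatorname{Im}\zeta<\pi\}$$
and $J$ with $\mathbb R$. In this coordinate $W(J)=\{0<\operatorname{Im}\zeta<\pi/2\}$, and the stabilizer of $J$ is generated by $\zeta\mapsto\zeta+L_j$. Lengths on $J$ are measured in this coordinate.

Any other side $J'$ is a bounded interval of $\mathbb R+i\pi$. Its *shadow* is $I(J,J')=J'-i\pi$, the mirror image of $J'$ in the geodesic bounding $W(J)$. The length of the shadow is
$$\ell(J,J')=2\log\coth(d/2),$$
where $d$ is the distance between $W(J)$ and $W(J')$. So $\ell$ is symmetric. Distinct shadows are disjoint, and hence $\ell(J,J')\le L_j$.

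A pair $(J,J')$ is *long* if $\ell(J,J')\ge10$. The *inner shadow* $I^\circ(J,J')$ consists of the points of the shadow at distance at least $10$ from both ends.

**Lemma 3.1.**

(a) *If $x\in I^\circ(J,J')$, then $x+i\pi\in I(J',J)$. Moreover, $W(J')$ contains every $\zeta\in S$ with $|\operatorname{Re}\zeta-x|\le1$ and $\operatorname{Im}\zeta\ge3\pi/4$.*

(b) *Modulo deck transformations, there are at most $6n$ ordered long pairs.*

(c) *$\Pi$ is injective on $I^\circ(J,J')\times(0,\pi)$.*

(d) *The part of $\bigsqcup_j\mathbb R/L_j\mathbb Z$ not covered by shadows of long pairs has length at most $Cn$.*

*Proof.* (a) Apply $\exp$, so that $J=(0,\infty)$ and $J'=(-v,-u)$. Reflection gives
$$I(J',J)=\Big(-\frac{u+v}2,\,-\frac{2uv}{u+v}\Big)\supset(-v/2,-2u).$$
A point $\rho e^{i\theta}$ lies in $W(J')$ exactly when $\rho^2+(u+v)\rho\cos\theta+uv<0$. Both assertions follow.

(b) The common perpendicular of the half-planes of a long pair has length less than $1/10$. It doubles to a closed geodesic in the double of the convex core, a surface of genus $n-1$ with two cusps. By the collar theorem these geodesics are simple and disjoint. So there are at most $3n$ of them.

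(c) Let $\gamma\ne\mathrm{id}$ be a deck transformation. It does not preserve $\{J,J'\}$, since it would then fix the midpoint of the common perpendicular. So the shadows $I(J,J')$, $I(J',J)$ and their $\gamma$-images are four disjoint intervals.

By (a), the rectangle in (c) is a union of geodesics joining the first two intervals. If it meets its $\gamma$-image, the two pairs of intervals are linked. Then the complete geodesics extending the two common perpendiculars cross. By the proof of (b), they cannot cross over the convex core. They also cannot cross in the half-plane of a side, since both would be perpendicular to its boundary.

(d) There is an absolute $\varepsilon_0>0$ such that, if $W(J')$ comes within $2\varepsilon_0$ of $x+i\pi/2$, then $(J,J')$ is long and $x\in I(J,J')$. Hence the perpendicular segments of length $\varepsilon_0$, drawn into the core from the uncovered points, are disjoint. Compare the area they sweep with $2\pi(n-1)$. ∎

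Doubling $\widetilde Y$ across $J\cup J'$ gives an annulus $\mathcal A(J,J')$. Its modulus and $\ell(J,J')$ are related by an increasing homeomorphism of $(0,\infty)$, since both are monotone functions of the same cross-ratio.

### Chains

A *chain of length $T$* for $f$ is a sequence of families $(Z^t_j)_{j\in\mathbb Z/n}$ as above, $0\le t\le T$, such that for $t<T$
$$0\in Z_0^t,\qquad Z^t_j\text{ is a component of }f^{-1}(Z^{t+1}_{j+1}).$$
We write $Y_t$, $\Pi_t$, $L_{t,j}$ for the associated objects. A primitive renormalization gives the constant chain $Z^t_j=K_j$.

The set $Y_{t+\tau}$ contains no critical value of $f^\tau$, and $f^{-\tau}(Y_{t+\tau})\subset Y_t$. So there are holomorphic maps $h:\widetilde Y_{t+\tau}\to\widetilde Y_t$ with
$$f^\tau\circ\Pi_t\circ h=\Pi_{t+\tau}.$$
We call them *lifts of $f^{-\tau}$*. They have the following properties.

**(L1)** If two lifts satisfy $h(\zeta)=\tilde h(\tilde\zeta)$, then $\tilde h=h\circ\gamma$ for a deck transformation with $\gamma(\tilde\zeta)=\zeta$. This is uniqueness of lifting.

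**(L2)** Let $J_*$ lie over $Z^{t+\tau}_{j+\tau}$. Then $\Pi_t h(W(J_*))$ is a component of the preimage of a funnel. It is an annulus surrounding one component of $f^{-\tau}(Z^{t+\tau}_{j+\tau})$.

Suppose that this component is $Z^t_j$. Then the annulus is homotopic to the funnel of $Z^t_j$. So $h$ is injective on $W(J_*)$ and extends to a homeomorphism of $J_*$ onto a side $J$ over $Z^t_j$. We say that $h$ *carries* $J_*$ to $J$. Every side $J$ arises in this way.

A lift factors into lifts through the intermediate times. If it carries a side, so do its successive factors, because $f(Z^t_j)=Z^{t+1}_{j+1}$.

**(L3)** Suppose that $h$ carries $J_*$ to $J$, and use their strip coordinates. By reflection, $h$ extends to a self-map of $\{|\operatorname{Im}\zeta|<\pi\}$ that is univalent on $\{|\operatorname{Im}\zeta|<\pi/2\}$. The Schwarz lemma gives
$$0<h'\le1\ \text{ on }\mathbb R,\qquad \operatorname{Im}h(\zeta)\le\operatorname{Im}\zeta\ \text{ on }S.$$
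If $d$ is the degree of $f^\tau$ on $Z^t_j$, then
$$h(\zeta+dL_{t+\tau,j+\tau})=h(\zeta)+L_{t,j}.\tag{3.1}$$
In particular $L_{t,j}\le dL_{t+\tau,j+\tau}$. Here $d\le2$ if $\tau\le n$, and $d=2^a$ if $\tau=an$.

**(L4)** Suppose that $h$ carries $J_*,J_*'$ to distinct sides $J,J'$. By reflection it defines a degree one holomorphic map $\mathcal A(J_*,J'_*)\to\mathcal A(J,J')$. Hence $\ell(J_*,J'_*)\le\ell(J,J')$.

A chain is *$\lambda$-steady* if for each $t$ there is a $\lambda$-quasiconformal homeomorphism $Y_0\to Y_t$ matching the ends with the same index. We use these maps to identify pairs of sides, modulo deck transformations, at different times. They change $L_{t,j}$ and $\operatorname{mod}\mathcal A(J,J')$ by a factor of at most $\lambda$. Constant chains are $1$-steady.

## 4. The length bound

**Theorem 4.1.** *There are absolute constants $M\in\mathbb N$ and $L_*$ with the following property. For every $L_{\max}$ there is $\lambda>1$ such that every $\lambda$-steady chain of length $Mn$ with*
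$$L:=\max_jL_{0,j}\le L_{\max}$$
*satisfies $L\le L_*$.*

*Proof.* We assume that $L$ exceeds a large absolute constant and derive a contradiction. The number $M$ is chosen after Step 2, and no earlier constant depends on it.

Take $\lambda$ so close to $1$ that every $L_{t,j}$, and every shadow length, differs from its value at time $0$ by at most $1$. By (L3), $L_{0,j}\le2(L_{0,k}+1)$ for all $j,k$. Hence
$$L/3\le L_{t,j}\le2L\qquad\text{for all }t,j.\tag{4.1}$$

Call an index $j$ *tame* if, at time $0$, the circle $\mathbb R/L_{0,j}\mathbb Z$ contains at most $m$ shadows of long pairs, and these cover all but length $m$ of it. By Lemma 3.1(b,d), we can fix an absolute integer $m$ such that at most $n/1000$ indices are not tame. For tame $j$ and every $t$:
$$\mathbb R/L_{t,j}\mathbb Z\ \text{ is covered, up to length $C$, by at most $m$ inner shadows.}\tag{4.2}$$

### Step 1. Long pairs do not return

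*If $\lambda$ is close enough to $1$, no lift of $f^{-an}$ with $1\le a\le m$ carries a long ordered pair at time $t+an$ to the same pair at time $t$.*

Otherwise take counterexamples with $\lambda\to1$ and with $L_{\max}$ and $a$ fixed. Center both shadows at $0$. The lengths of the two shadows, and the two geodesic lengths in (3.1), stay in a compact subset of $(0,\infty)$.

By (L4), a subsequence of the lifts converges to a degree one holomorphic map between annuli of equal modulus. Such a map is an isomorphism. In strip coordinates the limit is therefore an automorphism of $S$ preserving $\mathbb R$, that is, a translation. Now (3.1) gives $2^aL'=L'$ for some $L'>0$, which is absurd.

### Step 2. Intervals expand

Let $I$ be an interval of a side $J$ at time $t$. Put $f^\tau I=h^{-1}(I)$, where $h$ is a lift of $f^{-\tau}$ carrying a side to $J$. This is well defined modulo deck transformations, and $|f^\tau I|\ge|I|$.

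*There is an absolute $\eta>0$ such that, if $J$ lies over a tame index and $|I|\ge L/200$, then $|f^{mn}I|\ge|I|+\eta L$.*

No subinterval is shortened, so we may assume that $|I|=L/200$. By (4.2), $I$ contains an interval $I_1$ that lies in one inner shadow $I^\circ(J,J')$ and has length $\varepsilon L$, where $\varepsilon=1/(400(m+1))$.

Let $h$ and $\tilde h$ be lifts of $f^{-mn}$ carrying $J_*$ to $J$ and $\tilde J$ to $J'$. Write their sources in the strip coordinates of $J_*$ and $\tilde J$. Write both targets in the strip coordinate of $J$.

Put $\delta_0=2^{-m-3}\varepsilon$. By normal families and the equality case of the Schwarz lemma, there is an absolute $\sigma>0$ with the following property. If $s\in\mathbb R$ and $h'(s)\ge1-\sigma$, then
$$h(\zeta)=h(s)+i(\pi-\delta_0/4)\quad\text{for some $\zeta\in S$ with }|\operatorname{Re}\zeta-s|\le1,\ \operatorname{Im}\zeta\ge3\pi/4.\tag{4.3}$$

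Put $\eta=\sigma\varepsilon/4$, and suppose that $|f^{mn}I|<|I|+\eta L$. For $x\in I_1$ write $s=h^{-1}(x)$ and $\tilde s=\tilde h^{-1}(x+i\pi)$. We discard three sets of points $x$.

1. Those with $h'(s)<1-\sigma$. Since $\int_{I}(1/h'-1)\,dx<\eta L$, they have measure at most $\varepsilon L/4$.
2. Those with $|\tilde h'(\tilde s)|<\delta_0$. By Lemma 3.1(a), $I_1+i\pi$ lies in a shadow on $J'$, hence within one period of $J'$. By (3.1) and (4.1), $\tilde s$ ranges over an interval of length at most $2^{m+1}L$. So these points have measure at most $\varepsilon L/4$.
3. Those for which $s$ lies in no inner shadow. Since $|h^{-1}(I_1)|<L/3$ and $h'\le1$, they have measure at most $C$ by (4.2).

Some $x$ remains. Say $s\in I^\circ(J_*,J_*')$, and put $\xi=x+i(\pi-\delta_0/4)$.

By (4.3) and Lemma 3.1(a), $\xi=h(\zeta)$ with $\zeta\in W(J'_*)$. By Koebe's one-quarter theorem, applied to the reflected map $\tilde h$ on $D(\tilde s,\pi/2)$, also $\xi=\tilde h(\tilde\zeta)$ with $\tilde\zeta\in W(\tilde J)$. By (L1), $\tilde h=h\circ\gamma$ with $\gamma(\tilde\zeta)=\zeta$. Distinct sides have disjoint half-planes, so $\gamma\tilde J=J_*'$.

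Thus $h$ carries $(J_*,J'_*)$ to $(J,J')$. Factor $h$ through the times $t+an$, $0\le a\le m$. By (L2) and (L4), we obtain $m+1$ pairs with $\ell\ge20$ whose first sides lie over the same tame index. All of them are long at time $0$, so two of them coincide. This contradicts Step 1 and proves the claim.

Now fix
$$M=m\lceil2/\eta\rceil,\qquad T=Mn,\qquad G=f^T .$$
Let $I$ be an interval at time $0$ over a tame index $j$. Iterating the claim gives
$$|I|\ge L/200\quad\Longrightarrow\quad|f^TI|\ge2L\ge L_{T,j}.\tag{4.4}$$

### Step 3. Choice of a strip

For each $j$, choose a side over $Z^T_j$. In its strip coordinate put, for $s\in\mathbb R$,
$$\zeta_s=s+i\pi/4,\quad B_s=\overline{D(\zeta_s,1/4)},\quad w_j(s)=\Pi_T(\zeta_s),\quad r_j(s)=|\Pi_T'(\zeta_s)|/16 .$$
The functions $w_j$ and $r_j$ have period $L_{T,j}$. The map $\Pi_T$ is univalent on $D(\zeta_s,\pi/4)$, so $D(w_j(s),r_j(s))\subset\Pi_T(B_s)$. These disks contain no critical value of $G$. They are disjoint for different $j$, and for values of $s$ that are $1$-separated modulo $L_{T,j}$.

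Put $\delta=2^{-M}/1000$. Let $A=A(\delta)$ be the constant in (4.7) below, and let $\Lambda=\Lambda(A)$ be given by Lemma 2.3. Both are absolute.

The polynomial $G$ has at most $Mn$ critical values. Call $s$ *crowded* for $j$ if $D(w_j(s),r_j(s))$ is $\Lambda$-crowded with respect to them. Apply Lemma 2.2 to maximal $1$-separated sets of crowded parameters. It shows that the crowded parameters have total measure at most $Cn$ in $\bigsqcup_j\mathbb R/L_{T,j}\mathbb Z$. So, for a suitable absolute $C_1$, all but $n/1000$ indices have crowded parameters of measure at most $C_1$. Call these indices *clean*.

At time $0$, the shadows of long pairs have total length at least $nL/3-Cn$. Pairs with $\ell<L/60$ contribute at most $nL/10$. Pairs with a side over an index that is not tame, or not clean, contribute at most $nL/250$. So there is a pair $(J,J')$ at time $0$ with
$$\ell(J,J')\ge L/60$$
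whose sides lie over indices $j,k$ that are both tame and clean. We allow $j=k$.

### Step 4. Choice of a ray

We first show that
$$\int_0^{L_{T,j}}r_j(s)\,ds\le C\sqrt L\,\operatorname{diam}Z^T_j,\tag{4.5}$$
and likewise for $k$.

The vertical segments from $B_s$ down to $\mathbb R$ project injectively into the funnel and form a family of definite modulus. By Lemma 2.1,
$$\operatorname{dist}(\Pi_T(B_s),Z^T_j)\le C\operatorname{diam}Z_j^T.$$
By Koebe's theorem this distance is at least $r_j(s)/C$, and $\operatorname{diam}\Pi_T(B_s)\asymp r_j(s)$. So all the sets $\Pi_T(B_s)$ lie in one disk of radius $C\operatorname{diam}Z^T_j$. Each point belongs to $\Pi_T(B_s)$ for a set of $s\in[0,L_{T,j}]$ of measure at most $1/2$. Comparing areas gives $\int r_j^2\le C(\operatorname{diam}Z^T_j)^2$. The Cauchy–Schwarz inequality now gives (4.5).

Let $d$ be the larger of the diameters of $Z^T_j$ and $Z^T_k$. Consider the standard motion-invariant measure on straight lines. The lines meeting $Z^T_j\cup Z^T_k$ have measure at least $2d$. The lines meeting a disk of radius $\rho$ have measure $2\pi\rho$. By (4.5) and Fubini's theorem, there is a line $\Gamma$ that meets $Z^T_j\cup Z^T_k$, avoids the critical values of $G$, and satisfies
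$$\big|\{s\in[0,L_{T,j}]:\ \Gamma\cap D(w_j(s),\Lambda r_j(s))\ne\emptyset\}\big|\le C\sqrt L,\tag{4.6}$$
together with the same bound for $k$.

Follow $\Gamma$ from infinity until it first meets $Z^T_j\cup Z^T_k$. Let $\beta$ be the open ray traversed. Exchanging $J$ and $J'$ if necessary, we may assume that $\beta$ ends on $Z^T_j$.

### Step 5. The contradiction

Let $h$ be a lift of $G^{-1}$ that carries the chosen side over $Z^T_j$ to $J$. Let $I$ be the middle third of $I(J,J')$. By (4.4), $h^{-1}(I)$ contains a full period.

Points of $\beta$ near its endpoint lie in the funnel of $Z^T_j$, at arbitrarily small height in the strip coordinate. So there is $\zeta\in S$ such that $\Pi_T(\zeta)\in\beta$ and $\operatorname{Re}h(\zeta)$ is within $1$ of $I$. Lift by $G$ the part of $\beta$ from $\Pi_T(\zeta)$ to infinity, starting at $\Pi_0(h(\zeta))$. The resulting curve $\beta'$ tends to infinity and avoids $Z^0_j\cup Z^0_k$.

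The curve $\beta'$ starts in the embedded rectangle $\Pi_0(I^\circ(J,J')\times(0,\pi))$. This rectangle is bounded, and its horizontal ends accumulate only on $Z^0_j\cup Z^0_k$. So $\beta'$ leaves it through a vertical side. In the strip coordinate, $\beta'$ therefore meets every vertical segment over an interval of length at least $L/180-11$.

By (L3) and Koebe's theorem, $h(B_s)$ lies within a bounded distance of $h(s)$. Removing a bounded length from each end of the interval just found, we obtain an interval $X$ with $|X|\ge L/200$ and the following property. Whenever $h(s)\in X$, every vertical segment through $h(B_s)$ lies in the rectangle and meets $\beta'$.

Suppose that $h(s)\in X$ and $h'(s)\ge\delta$. Write $w=w_j(s)$ and $r=r_j(s)$. Let $g$ be the inverse branch of $G$ with $g(w)=\Pi_0(h(\zeta_s))$.

By Koebe's theorem, $h(B_s)$ contains a disk of radius $\delta/C$. So vertical segments give a family of modulus at least $\delta/C$ joining $E=\Pi_0(h(B_s))$ to $\beta'$. The map $\Pi_0\circ h$ is univalent on $D(\zeta_s,\pi/4)$, so $\operatorname{diam}E\le Cr|g'(w)|$. Lemma 2.1 yields
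$$\operatorname{dist}(g(w),\beta')<A\,r|g'(w)|,\tag{4.7}$$
where $A$ depends only on $\delta$. If $s$ is not crowded, Lemma 2.3 now shows that $\beta$ meets $D(w,\Lambda r)$.

So every $s\in h^{-1}(X)$ satisfies $h'(s)<\delta$, or is crowded, or belongs modulo $L_{T,j}$ to the set in (4.6). By (3.1), $h^{-1}(X)$ spans at most $2^M$ periods. Since $h'\le1$,
$$\frac L{200}\le|X|\le\delta\,2^{M+1}L+2^M\big(C_1+C\sqrt L\big)=\frac L{500}+2^M\big(C_1+C\sqrt L\big).$$
This is impossible when $L$ exceeds an absolute constant. ∎

## 5. Frames and the proof of Theorem A

Fix $n\ge2$ and write $F=f^n$. A *frame* is a pair of Jordan domains $0\in U\Subset V$ such that:

- $F:U\to V$ is proper of degree two;
- the sets $V_j=f^j(U)$, $1\le j\le n$, have pairwise disjoint closures.

Then each map $f^{n-j}:V_j\to V$ is conformal. The *modulus* of the frame is $\operatorname{mod}(V\setminus\overline U)$.

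Put $V^q=(F|_U)^{-q}(V)$. The *depth* of the frame is the supremum of all $q$ with $0\in V^q$. Up to this depth, the $V^q$ are nested Jordan domains. A frame of infinite depth is a primitive renormalization.

Call a chain *nested* if $Z^t_j\subset Z^{t+1}_j$ for all $t,j$. For constant chains, the next lemma is essentially in [K].

**Lemma 5.1.** *There are absolute constants $\lambda_0>1$ and $\mu\in(0,1]$ with the following property. For every nested $\lambda_0$-steady chain of length at least $n$ with $\max_j L_{0,j}\le L_*$, there is a frame $(U,V)$ of modulus at least $\mu$ with $Z^0_0\subset U$ and $Z_0^n\subset V$.*

*Proof.* Use strip coordinates of sides over $Z^t_0$, and put
$$\Omega_t(y)=Z^t_0\cup\Pi_t\{0<\operatorname{Im}\zeta<y\},\qquad y\le\pi/2 .$$
Let $V=\Omega_n(\pi/3)$, and let $U$ be the component of $F^{-1}(V)$ containing $0$. Then $F:U\to V$ has degree two.

Let $h$ be the corresponding lift of $F^{-1}$. The function $\operatorname{Im}\zeta-\operatorname{Im}h(\zeta)$ is nonnegative, harmonic and $2L_{n,0}$-periodic. Nesting gives $L_{0,0}\le L_{n,0}$, so by (3.1) its mean at height $y$ is at least $y/2$. The period is bounded above. By Harnack's inequality, the function is at least an absolute constant $\alpha\in(0,1/2)$ at height $\pi/3$. Thus
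$$U\subset\Omega_0(\pi/3-\alpha).$$

For $0\le t\le n$, the inclusion $Y_n\subset Y_t$ lifts to a map $\iota:S\to S$ with $\iota(\zeta+L_{n,0})=\iota(\zeta)+L_{t,0}$. Normalize it by a real translation. As $\lambda_0\to1$, every limit of such maps is a real translation. Indeed, if $L_{n,0}$ has a positive limit, the limit map induces a degree one self-map of an annulus. If $L_{n,0}\to0$, the limit map has derivative $1$. So, for $\lambda_0$ close enough to $1$,
$$\Omega_t(\pi/3-\alpha/2)\subset V\subset\Omega_t(\pi/3+\alpha/2).$$
Taking $t=0$ gives $\operatorname{mod}(V\setminus\overline U)\ge\alpha/(2L_*)$.

For $0<t<n$, (L3) places the closure of $f^t(U)$ in the union of $Z^t_t$ and its funnel in $Y_t$. This union is disjoint from $\overline V$. If $\overline{V_j}$ met $\overline{V_k}$ for some $j<k$, applying $f^{n-k}$ would contradict this. ∎

**Proof of Theorem A.** The constant chain $Z^t_j=K_j$ is nested and $1$-steady. Theorem 4.1, with $L_{\max}=L$, gives $L\le L_*$. Lemma 5.1 gives a frame of modulus at least $\mu$ with $K_0\subset U$. It has infinite depth, and its filled Julia set is $K_0$ by (F1). Finally, $K_j\subset V_j$ is disjoint from $V$ for $0<j<n$. ∎

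For the parameter plane we need a version with finite depth.

**Proposition 5.2 (improvement).** *For every $\nu>0$ there is $N=N(\nu)$ with the following property. If $f$ has a frame $(U,V)$ of modulus at least $\nu$ and depth at least $N+1$, then it has a frame $(U',V')$ of modulus at least $\mu$ with*
$$V^N\subset V',\qquad V^{N+1}\subset U'.$$
*In particular, the depth drops by at most $N$.*

*Proof.* Put $m_q=\operatorname{mod}(V\setminus\overline{V^q})$. This sequence increases, and $m_1\ge\nu$. Let $m_*$ be a large absolute constant, and let $\theta=\theta(\nu)>0$ be small. Set $N=1+M\lceil m_*/\theta\rceil$.

*Case 1: $m_N>m_*$.* Let $d=\operatorname{diam}V^N$. Then $V\supset D(0,Rd)$, where $R$ is large when $m_*$ is. Define a univalent function $\chi$ on $V$ by $\chi(F(z))=z^2$, $z\in U$. We have $|\chi|\le d^2$ on $V^N$. By Koebe's theorem, $|\chi|\le CRd^2$ on $V'=D(0,Rd/2)$. So
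$$U'=(F|_U)^{-1}(V')\subset D(0,C\sqrt R\,d).$$
For large $R$, the pair $(U',V')$ is a frame of modulus at least $1$.

*Case 2: $m_N\le m_*$.* Choose $q\ge1$ with $q+M\le N$ and $m_{q+M}-m_q\le\theta$. Let $Z^{Mn}_j$ be the preimage of $\overline{V^q}$ under $f^{n-j}:V_j\to V$, identifying the indices $n$ and $0$. Pulling back along the frame gives a nested chain of length $Mn$. Each $Z^t_j$ is the copy in $V_j$ of some $\overline{V^a}$ with $q\le a\le q+M$. The annuli $V_j\setminus Z^0_j$ show that $L_{0,j}\le\pi/\nu$.

We claim that the chain is $\lambda$-steady, with $\lambda\to1$ as $\theta\to0$. Consider two of the annuli $V\setminus\overline{V^a}$. They are nested and share their outer boundary. Their moduli lie in $[\nu,m_*]$ and differ by at most $\theta$.

Uniformize both annuli and reflect the inclusion across the outer circle. As $\theta\to0$, every limit of these inclusions is a rotation. So the inclusion is $C^1$-close to a rotation on a definite collar of the outer circle. Interpolating with a radial stretch gives a $\lambda$-quasiconformal map between the two annuli that is the identity near $\partial V$. Transport these maps to the $V_j$ and extend them by the identity. This proves the claim.

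For small $\theta$, Theorem 4.1 applies with $L_{\max}=\pi/\nu$. Lemma 5.1 then gives the required frame. ∎

## 6. Proof of Theorem B

Fix a primitive copy $\mathcal M'$ of period $n$. Define the polynomials
$$b(c)=(f_c^{n-1})'(c),\qquad\varphi_k(c)=b(c)\,f_c^{kn}(0).$$
Thus $\varphi_k$ is the critical orbit of $F$ in the coordinate where $F(z)=\varphi_1+z^2+\cdots$. If $f_c$ has a frame, then $b(c)\ne0$.

**Lemma 6.1.** *Consider frames of modulus at least $\mu/2$ and depth at least $2$.*

(a) *On $V^2$ we have $|F(z)-F(0)|\asymp|b||z|^2$ and $|F'(z)|\asymp|b||z|$.*

(b) *If the depth is at least $q+1\ge2$, then $|b|\operatorname{diam}V^{q+1}\ge1/C$. Moreover, $|b|\operatorname{dist}(V^{q+1},\partial V^q)\ge\delta_q$, where $\delta_q\in(0,1)$ depends only on $q$.*

(c) *If the depth is infinite, then $|b|\operatorname{diam}K_0\le C$, and $|F'|\le C$ on $K_0$.*

(d) *There is an absolute $R$ such that, if the depth is at least $l+1$ and $|\varphi_1|\ge R$, then $|\varphi_l-\varphi_k|\ge1$ for $1\le k<l$.*

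(e) *There is an absolute $\varepsilon_1\in(0,1)$ such that, if the depth is infinite and $|\varphi_1|\le\varepsilon_1$, then $F$ has an attracting fixed point.*

*Proof.* The univalent function $\chi$ on $V$ defined by $\chi(F(z))=z^2$ has derivative $1/b$ at $F(0)\in U$. It has bounded distortion on $U$. This gives (a).

By (a),
$$\operatorname{diam}V^{q+1}\le\operatorname{diam}V^q\le C|b|(\operatorname{diam}V^{q+1})^2.$$
Also $\operatorname{mod}(V^q\setminus\overline{V^{q+1}})\ge2^{-q-1}\mu$. This gives (b).

For (c), apply (a) at a point of $K_0$ of maximal absolute value. The derivative bound then follows from (a).

For (d), part (a) gives $|\varphi_{a+1}-\varphi_1|\asymp|\varphi_a|^2$ for $a<l$. If $R$ is large, then $|\varphi_{a+1}|\ge2|\varphi_a|$ by induction.

For (e), fix a small absolute $\rho$. By (a) and (b), $F$ maps $D(0,\rho/|b|)$ into $D(0,\rho/(2|b|))$ when $|\varphi_1|\le\rho/4$. ∎

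### The type of a frame

Given a frame, let $v\in V_1$ be the point with $f^{n-1}(v)=0$. Choose a homeomorphism $\psi$ of $\mathbb C$, compactly supported in $V_1$, with $\psi(c)=v$. The critical point of the branched covering $\psi\circ f$ has period $n$.

Any two choices of $\psi$ are isotopic through such choices. So the Thurston class of $\psi\circ f$ depends only on the frame. We call it the *type* of the frame. The Thurston class is constant along any continuous path of such coverings. We need two observations.

First, Proposition 5.2 preserves the type. Indeed, $V^N$ contains both $0$ and $F(0)$. So $\psi$ can be supported in $f(V^{N+1})$, which lies in $V_1\cap V'_1$.

Second, frames of infinite depth have the same type exactly when their parameters lie in the same primitive copy. For such a frame, $\psi$ can be supported arbitrarily close to $K_1$, so the type depends only on $c$. By (F1), the sets $K_j$ vary upper semicontinuously along a copy. Hence the type is locally constant on the copy, and so constant. At the center it is the class of the polynomial itself. By (F2), different copies have different types.

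**Lemma 6.2 (perturbation).** *Given $n$, $l\ge1$ and a bounded set of parameters, there is $r>0$ with the following property. Suppose that $c$ lies in this set and has a frame of modulus at least $\mu$ and depth at least $l+2$. Then every $c'\in D(c,r)$ has a frame of the same type, with modulus at least $\mu/2$ and depth at least $l$.*

*Proof.* In this proof, constants may depend on $n$, $l$ and the bounded set.

Let $V'$ be the domain bounded by the core curve of $V\setminus\overline U$. Since $0\in V'$ and $c\notin V$, we have $\operatorname{diam}V'\le C|c|$. By Lemma 6.1(b), the distances from $\partial V'$ to $U$ and to $\partial V$ are bounded below. So is the distance from $V^2$ to $\partial U$.

Put $U'=\{z\in U:f_{c'}^n(z)\in V'\}$. For small $r$, Rouché's theorem shows that $f^n_{c'}:U'\to V'$ is proper of degree two, with $0\in U'\Subset U$. Its modulus is at least $\mu/2$.

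The set $f_c^n(\overline{U'})$ stays a definite distance from $\partial V$. The maps $f_c^{n-j}$ are uniformly Lipschitz on bounded sets, so $f_c^j(\overline{U'})$ stays a definite distance from $\partial V_j$. Hence $f_{c'}^j(\overline{U'})\subset V_j$ for small $r$, and $(U',V')$ is a frame.

For $a\le l$ we have $f_c^{an}(0)\in V^2$, so $f_{c'}^{an}(0)\in U$. Thus the new depth is at least $l$. Finally, along the segment from $c$ to $c'$ we can choose $\psi$ continuously with support in $V_1$. So the type is unchanged. ∎

### Lemniscates

Put $N=N(\mu/2)$ and $\rho=\delta_{N+2}$. Both are absolute constants.

Let $c_0\in\mathcal M'$. By Theorem A and Lemma 6.1(c), all the numbers $\varphi_k(c_0)$ are bounded by an absolute constant. By the pigeonhole principle, there are indices with
$$1\le k<l\le l_*,\qquad l-k\ge N+3,\qquad|\varphi_l(c_0)-\varphi_k(c_0)|\le\rho/2,$$
where $l_*$ is absolute. Put $\Phi=\varphi_l-\varphi_k$. Let $\Delta=\Delta(c_0)$ be the component of $\{|\Phi|<\rho\}$ containing $c_0$. It is bounded and simply connected.

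**Proposition 6.3.** *We have $|\varphi_1|\le R$ on $\Delta$. All zeros of $\Phi$ in $\Delta$ lie in $\mathcal M'$. Their number, counted with multiplicity, is bounded by an absolute constant.*

*Proof.* Call $c$ *good* if it has a frame of the type of $\mathcal M'$, with modulus at least $\mu$ and depth at least $l+2$. The parameter $c_0$ is good, by the proof of Theorem A.

Let $c\in\Delta$ be good, and let $c'\in\Delta\cap D(c,r)$, with $r$ from Lemma 6.2. Then $c'$ has a frame of the same type, with modulus at least $\mu/2$ and depth at least $l$. For this frame,
$$F^k(0)\in V^{l-k}\subset V^{N+3}.$$
Since $|\Phi(c')|<\rho$, Lemma 6.1(b) gives $F^l(0)\in V^{N+2}$. So the depth is in fact at least $l+N+2$. By Proposition 5.2, $c'$ is good.

Since $\Delta$ is connected, all its points are good. Lemma 6.1(d) gives $|\varphi_1|\le R$ on $\Delta$.

At a zero of $\Phi$ in $\Delta$ we have $F^l(0)=F^k(0)$, so the frame has infinite depth. It has the type of $\mathcal M'$, so the zero lies in $\mathcal M'$. Straightening sends these zeros injectively to roots of $Q_l-Q_k$. So there are at most $2^l$ of them.

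It remains to bound their multiplicities. Recall that $b\ne0$ on $\Delta$. If $0$ is strictly preperiodic, the zero is simple by (F3). Otherwise $0$ has some period $p\ge n$. With $u=(l-k)n$,
$$Q_{ln}-Q_{kn}=Q_u\prod_{a=0}^{kn-1}(Q_{u+a}+Q_a).$$
Here $p$ divides $u$, and a factor of the product vanishes only if $p$ divides $a$. At such a parameter $Q'_{jp}=Q_p'\ne0$ for all $j\ge1$. So each vanishing factor has a simple zero, and the multiplicity is at most $k+1$. ∎

**Proof of Theorem B.** After uniformizing $\Delta(c_0)$, the function $\Phi/\rho$ becomes a Blaschke product of bounded degree. Its absolute value at $c_0$ is at most $1/2$. So $c_0$ is within a bounded hyperbolic distance, in $\Delta(c_0)$, of a zero of $\Phi$.

All such zeros straighten to roots of the polynomials $Q_l-Q_k$ with $k<l\le l_*$. So they belong to a subset of $\mathcal M'$ whose cardinality is bounded by an absolute constant.

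Only finitely many domains $\Delta(c_0)$ occur, and their union is connected. Let $\Omega$ be this union together with its bounded complementary components. Then $\Omega$ is a bounded simply connected domain. By the maximum principle, $|\varphi_1|\le R$ on $\Omega$.

The connected set $\mathcal M'$ is covered by a bounded number of hyperbolic disks of $\Omega$ of bounded radius. Hence its hyperbolic diameter in $\Omega$ is bounded. By Koebe's theorem,
$$\operatorname{diam}\mathcal M'\le Cd,\qquad d=\operatorname{dist}(c_H,\partial\Omega).$$

Since $\varphi_1(c_H)=0$, the Schwarz lemma gives $|\varphi_1|\le\varepsilon_1$ on $D(c_H,\varepsilon_1d/R)$. Parameters on $\partial H\subset\mathcal M'$ have no attracting cycle. So, by Theorem A and Lemma 6.1(e), this disk does not meet $\partial H$. This proves the inequality.

The main components of distinct copies are disjoint subsets of $\mathcal M$. Summing their areas gives $\sum(\operatorname{diam}\mathcal M')^2<\infty$. ∎

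## 7. Proofs of the corollaries

**Corollary C.** By Theorem B, the copies containing $c$ shrink to $\{c\}$. So MLC holds at $c$ by (F4). It also follows that $c\in\partial\mathcal M$. A parameter with an invariant line field on its Julia set lies in the interior of $\mathcal M$ [McM, Chapter 4], so $f_c$ has none.

Theorem A gives, at infinitely many levels, annuli $V\setminus K_0$ of definite modulus that miss the postcritical set. Such unbranched a priori bounds imply local connectivity of the Julia set, by the theorem of Hu and Jiang [J]. The assertion about area follows from Theorem B and the Borel–Cantelli lemma. ∎

**Corollary E.** By Theorem A and Corollary C, only finitely many renormalizations are primitive. If the relative periods were bounded, then a priori bounds and MLC at $c$ would both hold, by the main theorem of [DL]. ∎

**Corollary D.** By Yoccoz's theorem we may assume that $f_c$ is infinitely renormalizable. Satellite renormalizations of real maps have relative period $2$. So MLC holds at $c$ by Corollary E. ∎

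**Corollary F.** If infinitely many levels are satellite, the statement is proved in [LP]. Otherwise there are primitive levels of arbitrarily large period $n$. For such a level and an invariant probability measure $\omega$ on $J_\infty$, Lemma 6.1(c) gives
$$\int\log|f'|\,d\omega=\int_{K_0}\log|(f^n)'|\,d\omega\le\frac{\log C}{n}.$$
So the exponent is at most $0$. Exponents of invariant measures on the Julia set are nonnegative [P], so it equals $0$.

Apply this to the limits of the empirical measures of the orbit of $c$. Since $\log|f'|$ is upper semicontinuous, the upper exponent at $c$ is at most $0$. In the absence of attracting cycles, the lower exponent at $c$ is at least $0$ [LPS]. ∎

## References

- **[BLOT]** A. Blokh, G. Levin, L. Oversteegen, V. Timorin, *Maps with no a priori bounds*, arXiv:2205.03157.
- **[BS]** I. Benjamini, O. Schramm, *Recurrence of distributional limits of finite planar graphs*, Electron. J. Probab. 6 (2001).
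- **[CS]** D. Cheraghi, M. Shishikura, *Satellite renormalization of quadratic polynomials*, arXiv:1509.07843.
- **[D]** D. Dudko, *On the MLC conjecture and the renormalization theory in complex dynamics*, arXiv:2512.24171.
- **[DH1]** A. Douady, J. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. d'Orsay, 1984–85.
- **[DH2]** A. Douady, J. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. ÉNS 18 (1985).
- **[DH3]** A. Douady, J. Hubbard, *A proof of Thurston's topological characterization of rational functions*, Acta Math. 171 (1993).
- **[DL]** D. Dudko, M. Lyubich, *MLC at Feigenbaum points*, Publ. Math. IHÉS (2026); arXiv:2309.02107.
- **[GS]** J. Graczyk, G. Świątek, *Polynomial-like property for real quadratic polynomials*, Topology Proc. 21 (1996).
- **[H]** J. Hubbard, *Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz*, in Topological Methods in Modern Mathematics, 1993.
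- **[J]** Y. Jiang, *Infinitely renormalizable quadratic polynomials*, Trans. Amer. Math. Soc. 352 (2000).
- **[K]** J. Kahn, *A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics*, arXiv:math/0609045.
- **[KKL]** J. Kahn, A. Kapiamba, M. Lyubich, *MLC for parabolically bounded primitive renormalization*, arXiv:2606.27272.
- **[KL1]** J. Kahn, M. Lyubich, *A priori bounds for some infinitely renormalizable quadratics: II. Decorations*, Ann. Sci. ÉNS 41 (2008).
- **[KL2]** J. Kahn, M. Lyubich, *A priori bounds for some infinitely renormalizable quadratics: III. Molecules*, arXiv:0712.2444.
- **[KL3]** J. Kahn, M. Lyubich, *A priori bounds for some infinitely renormalizable quadratics: IV. Elephant eyes*, arXiv:2601.21905.
- **[Le]** G. Levin, *Rigidity and non local connectivity of Julia sets of some quadratic polynomials*, arXiv:0710.4406.
- **[LP]** G. Levin, F. Przytycki, *On invariant measures of "satellite" infinitely renormalizable quadratic polynomials*, arXiv:2212.13070.
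- **[LPS]** G. Levin, F. Przytycki, W. Shen, *The Lyapunov exponent of holomorphic maps*, Invent. Math. 205 (2016).
- **[LS]** G. Levin, S. van Strien, *Local connectivity of the Julia set of real polynomials*, Ann. of Math. 147 (1998).
- **[Ly]** M. Lyubich, *Dynamics of quadratic polynomials, I–II*, Acta Math. 178 (1997).
- **[LY]** M. Lyubich, M. Yampolsky, *Dynamics of quadratic polynomials: complex bounds for real maps*, Ann. Inst. Fourier 47 (1997).
- **[McM]** C. McMullen, *Complex Dynamics and Renormalization*, Princeton University Press, 1994.
- **[P]** F. Przytycki, *Lyapunov characteristic exponents are nonnegative*, Proc. Amer. Math. Soc. 119 (1993).
- **[Sch]** D. Schleicher, *On fibers and local connectivity of Mandelbrot and Multibrot sets*, Proc. Sympos. Pure Math. 72 (2004).
- **[Su]** D. Sullivan, *Bounds, quadratic differentials, and renormalization conjectures*, AMS Centennial Publications II, 1992.
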